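\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\proof{\noindent{\bf Proof.\ }}
\def\qed{~~\vrule height8pt width4pt depth0pt\medskip}
\def\ex{{\bf E}}
\def\pr{{\bf P}}
\def\eps{\epsilon}
\def\PA{\mathcal P}
\def\Gd{\mathcal G_{\bf d}}
\def\Gnd{\mathcal G_{n,d}}
\def\step#1{\smallskip\noindent{\em #1}}

\title{Large deviations for induced subgraphs and colourings\\ of sparse random graphs with given degree sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gd$ be the uniformly random graph with a given bounded degree sequence. We determine the exponential order of the probability that $\Gd$ has a colouring with any prescribed local statistics. The rate is the least cost of planting a finite structure that contains such a colouring, and this cost is the maximum of an explicit functional over the fixed points of a recursion on a tree. No convexity assumption is needed. As applications we obtain, for every $d\ge3$, the exponential order of the number of $d$-regular graphs that have a large independent set, a small bisection, or a proper colouring with a given number of colours.
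\end{abstract}

\section{Introduction}

Write $\Gd$ for the uniformly random simple graph on $[n]$ with degree sequence $\bf d$, and $\Gnd$ when all degrees equal $d$. Much is known about the subgraph $G_S$ induced on a set $S$ that is chosen in advance. Gao, Su and Wormald~\cite{GSW} found an asymptotic formula for $\pr(G_S=H)$ when the degrees are small, allowing $S$ to have linear size. Isaev and McKay~\cite{IM} have recently given counting results that apply when the average degree is any power of $n$. Usually, however, one wants to know whether {\em some} set $S$ induces a graph of a given kind. Summing over $S$ gives the expected number of such sets. This can exceed the probability that one exists by an exponential factor, because a graph with one such set tends to have many.

Independent sets show the difficulty. Bollob\'as~\cite{Bo} bounded the independence ratio of $\Gnd$ by counting independent sets, and McKay~\cite{McK} improved the bound by counting sets with extra structure. Ding, Sly and Sun~\cite{DSS} found the right structure to count when $d$ is large. General forms of such first moment bounds were developed by Bowen~\cite{Bw} and by Backhausz and Szegedy~\cite{BS}. Backhausz, Bordenave and Szegedy~\cite{BBS} proved a converse under a second moment hypothesis.

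For dense binomial random graphs, Chatterjee and Varadhan~\cite{CV} showed that the cheapest way to achieve a rare event is to impose a block structure on the vertices. For sparse graphs, the large deviation principle of Bordenave and Caputo~\cite{BC} governs the neighbourhood statistics of the graph, but these do not detect a large independent set or a small cut. The large deviations of Borgs, Chayes and Gamarnik~\cite{BCG} count colourings of one graph, whereas we wish to count graphs. Bayati, Gamarnik and Tetali~\cite{BGT} proved that the probability of colourability has an exponential rate in the Erd\H os--R\'enyi model. Their interpolation method gives no formula, and it needs a convexity property that fails for problems such as minimum bisection (see~\cite{Hu}). The recent proof of the M\'ezard--Parisi formula~\cite{OAI} concerns typical values in a class of models to which interpolation applies. For the rates of rare events there are non-rigorous predictions by Rivoire~\cite{Ri}.

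In this paper we find the exponential order of the probability that $\Gd$ has a colouring with prescribed local statistics, for all such statistics and all bounded degree sequences with a limiting degree distribution. We show that a cheapest way to obtain the colouring is always to plant a finite structure on the half-edges and pair these at random, and we compute the cost of doing so. We treat only the existence of colourings, and not the probability that none exists.

The results are stated in Section~\ref{s:results}. Section~\ref{s:planted} bounds the cost of a planted structure from above, and Section~\ref{s:first} gives a matching first moment bound. In Section~\ref{s:switch} we use switchings to give an arbitrary coloured graph the local statistics of a planted one. These parts are combined in Section~\ref{s:synthesis}.

Several ingredients come from earlier work. The functional we use is the Bethe free energy, which was shown to give the cost of planting under a convexity hypothesis by Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a~\cite{CKPZ}; see~\cite{DM} for its fixed points in a non-convex case. The pinning argument is from~\cite{Mo,CKPZ}, and counting many samples from one state is in the spirit of Subag~\cite{Su}. Monotone recursions on channels are standard in coding theory~\cite{KYMP}, and Lemma~\ref{l:endo} is an endogeny statement in the sense of~\cite{AB}. The switchings are a local version of Marton's coupling~\cite{Ma}.

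\section{Main results}\label{s:results}

Throughout, $\Delta$ is fixed, the sequence ${\bf d}=(d_1,\ldots,d_n)$ has even sum $M$, and $1\le d_i\le\Delta$. We assume that the proportion of vertices of degree $k$ tends to $\lambda_k$, and put $\bar d=\sum_k k\lambda_k$. Distances between distributions are in total variation, and a.a.s.\ means with probability $1-o(1)$.

An {\em alphabet} is a finite set with an involution $y\mapsto\bar y$, called conjugation. A {\em labelling} of a graph gives a letter to each half-edge so that the two halves of every edge have conjugate letters. Its {\em profile} is the distribution of the multiset of letters at a uniformly random vertex. For instance, a vertex colouring gives a labelling in which each half-edge carries the ordered pair of colours at its near and far ends. If the colouring is the indicator of $S$, the profile records the size of $S$ and the degree distribution of $G_S$. Statistics of larger radius can be recorded by enlarging the alphabet, as in Section~\ref{s:synthesis}.

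Consider a distribution on multisets of letters, or on words, whose size has law $(\lambda_k)$. Let $\bar d\,p(y)$ be the expected number of occurrences of $y$, and call the distribution {\em balanced} if $p(y)=p(\bar y)$ for all $y$. A {\em star law} is a balanced distribution $\mu$ on words $w=(w_1,\ldots,w_k)$ over some alphabet $\mathcal Y$; we discard letters with $p(y)=0$. Let $\nu$ be a balanced distribution on multisets over $\mathcal X$. We say that $\mu$ {\em refines} $\nu$ if some map $\mathcal Y\to\mathcal X$ commuting with conjugation sends $\mu$ to $\nu$ when the order of the letters is forgotten.

A vector $\bf c$ that gives a number of vertices for each word is {\em feasible} if $y$ and $\bar y$ occur equally often in total, and an even number of times when $y=\bar y$. Balance is a linear condition with integer coefficients. So for every large $u$ there is a feasible ${\bf c}=u\mu+O(1)$ with the same support as $\mu$.

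Fix a star law $\mu$. A {\em channel} is a rule that takes a letter and produces a random output. Giving the letter the law $p$, we identify a channel with the law $\pi$ of the posterior distribution of the letter. Thus $\pi$ is a probability measure, with mean $p$, on the simplex of distributions on $\mathcal Y$. Define a channel $T\pi$ as follows. Given $y$, choose a word $w$ and a position $i$ with $w_i=\bar y$, with probability proportional to $\mu(w)$. Output the length of $w$, the position $i$, and independent outputs of $\pi$ for the letters $w_j$, $j\ne i$. With $\varphi(x)=x\log x$, put
\begin{align*}
I_*(\pi)&=\sum_k\lambda_k\int\varphi\Big(\sum_w\mu(w\mid k)\prod_{i=1}^k\frac{m_i(w_i)}{p(w_i)}\Big)\,\pi(dm_1)\cdots\pi(dm_k),\\
J(\pi,\pi')&=\int\varphi\Big(\sum_y\frac{m(y)m'(\bar y)}{p(y)}\Big)\,\pi(dm)\,\pi'(dm'),\\
B(\pi)&=I_*(\pi)-\frac{\bar d}2J(\pi,\pi).
\end{align*}
Finally, define
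\begin{equation}\label{e:rate}
\beta(\mu)=\max\{B(\pi):T\pi=\pi\},\qquad R(\nu)=\inf\{\beta(\mu):\mu\text{ refines }\nu\}.
\end{equation}
The maps $T$ and $B$ are weakly continuous, and fixed points exist by Lemma~\ref{l:mono}, so the maximum is attained. Let $\mathcal E(\nu,\eps)$ be the event that the graph has a labelling with profile within $\eps$ of $\nu$. Our main theorem is proved in Section~\ref{s:synthesis}.

\begin{thm}\label{t:main}
(i) For every balanced $\nu$, in $\Gd$,
$$
\lim_{\eps\to0}\liminf_{n\to\infty}\frac1n\log\pr\big(\mathcal E(\nu,\eps)\big)
=\lim_{\eps\to0}\limsup_{n\to\infty}\frac1n\log\pr\big(\mathcal E(\nu,\eps)\big)=-R(\nu).
$$
(ii) Let $\mu$ be a star law. Let $\bf c$ be feasible, with the same support as $\mu$ and word lengths agreeing with $\bf d$, and suppose that ${\bf c}/n\to\mu$. Then, with probability at least $e^{-(\beta(\mu)+o(1))n}$, the graph $\Gd$ has a labelling whose word counts, for some ordering of the half-edges at each vertex, are exactly $\bf c$.
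\end{thm}

Part (ii) allows us to count graphs with exact properties. To each property below we associate a compact set $\mathcal K$ of balanced profiles of vertex colourings of $d$-regular graphs:
\begin{description}
\item{(a)} having an independent set of size at least $an$, where $0<a<1/2$: here $\mathcal K$ consists of the profiles of independent sets of density $a$;
\item{(b)} having a bisection with at most $bn$ edges between its sides, where $b>0$: here $\mathcal K$ consists of the profiles of bisections with at most $b$ such edges per vertex;
\item{(c)} being $q$-colourable, where $q\ge3$: here $\mathcal K$ consists of the profiles of proper $q$-colourings.
\end{description}

\begin{cor}\label{c:count}
Fix $d\ge3$ and one of the properties (a)--(c). As $n\to\infty$ with $dn$ even, the number of $d$-regular graphs on $[n]$ with this property is
$$
\frac{(dn)!}{2^{dn/2}(dn/2)!\,(d!)^n}\,\exp\Big(-n\inf_{\nu\in\mathcal K}R(\nu)+o(n)\Big).
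$$
\end{cor}
\proof The first factor is within a constant factor of the number of all $d$-regular graphs. A graph with the property has a labelling with profile within $o(1)$ of $\mathcal K$. So the upper bound follows from Theorem~\ref{t:main}(i), on covering $\mathcal K$ by finitely many small balls.

For the lower bound, let $\mu$ refine a member of $\mathcal K$, let $C$ be a large constant, and take a feasible ${\bf c}=(n-C)\mu+O(1)$. Apply Theorem~\ref{t:main}(ii) to the vertices covered by $\bf c$, and put a fixed $d$-regular graph on the other $n'=C+O(1)$ vertices. This loses only a factor $n^{O(1)}$.

For (a) and (c), use a bipartite graph if $n'$ is even. If $n'$ is odd, take a bipartite $d$-regular graph on $n'-1$ vertices, delete $d/2$ disjoint edges, and join a new vertex to their ends. This graph is 3-colourable and has an independent set of size $(n'-1)/2$. For (b), use a graph whose components have at most $2d+3$ vertices. It can be split in any proportion by cutting $O(d^2)$ edges. In each case the whole graph has the property if $C$ is large. \qed

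The set where $R$ vanishes describes the typical graph. In the pairing model, the distance from $\nu$ to the nearest profile changes by $O(1/n)$ under a switching, so it is exponentially concentrated~\cite[Theorem 2.19]{W}. Hence $R(\nu)=0$ exactly when $\mathcal E(\nu,\eps)$ holds a.a.s.\ for every $\eps>0$.

\section{Planted pairings}\label{s:planted}

We now work in the pairing model. Vertex $i$ is a bucket of $d_i$ ordered points, and a {\em pairing} is a perfect matching of the $M$ points. We write $a'$ for the partner of a point $a$. A uniformly random pairing is simple with probability bounded away from zero, and conditional on this it gives $\Gd$ (see~\cite{W}). We write $H$ for entropy, $h$ for the binary entropy function, and $H_0=\log(M-1)!!$. For a star law, put
$$
f(\mu)=H(w\mid k)-\frac{\bar d}2H(p).
$$
Assign words to the buckets and then pair the points letter by letter. By Stirling's formula, the number of labelled pairings with feasible word counts $\bf c$ is
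\begin{equation}\label{e:count}
\exp\big(H_0+nf({\bf c}/n)+O(\log n)\big).
\end{equation}
A uniformly random one of these is called a {\em planted pairing}. The aim of this section is to show that its entropy is at least $H_0-(\beta(\mu)+o(1))n$ when the labels are forgotten.

We first need some facts about channels. Write $\pi\preceq\sigma$ if an output of $\pi$ can be produced from an output of $\sigma$ and independent randomness, without knowing the letter. By Blackwell's theorem~\cite{Bl} this is the convex order. In particular, an increasing sequence of channels converges weakly to a channel that dominates all its terms. Put $\kappa(\pi)=\int\|m\|^2\pi(dm)$. If $m'$ is a posterior with law $\sigma$, and $m$ is a posterior with law $\pi$ computed from part of the same data, then
\begin{equation}\label{e:pyth}
\ex\|m'-m\|^2=\kappa(\sigma)-\kappa(\pi).
\end{equation}
Also, $J(\pi,\pi')$ is the mutual information between an output of $\pi$ for $y$ and an output of $\pi'$ for $\bar y$.

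Let $0\le\eps<1$. The {\em mark} of a point shows its letter with probability $\eps$ and is otherwise blank, independently for all points. The mark of a word is the list of the marks of its points, so it includes the length. Define $T_\eps$ like $T$, but with the mark of $w$ added to the output. Let $U_i$ be independent outputs of $\pi$ for the letters of a word with law $\mu$, and put
$$
I_\eps(\pi)=\ex\log\frac{\pr(U_1,\ldots,U_k\mid\text{mark})}{\prod_i\pr(U_i)},\qquad B_\eps(\pi)=I_\eps(\pi)-\frac{\bar d}2J(\pi,\pi).
$$
Here $\pr(U_i)$ refers to a letter with law $p$. Then $T_0=T$ and $I_0=I_*$. By convexity of relative entropy, $B_\eps\ge B$. The map $T_\eps$ is monotone, and $T_\eps$ and $B_\eps$ are continuous.

\begin{lemma}\label{l:mono}
If $\pi\preceq T_\eps\pi$, then $T_\eps^j\pi$ increases to a fixed point $\sigma$ of $T_\eps$ with $B_\eps(\sigma)\ge B(\pi)$. In particular, $B(\pi)\le\beta(\mu)$ whenever $\pi\preceq T\pi$.
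\end{lemma}
\proof It suffices to show that $B_\eps(\pi')\ge B_\eps(\pi)$, where $\pi'=T_\eps\pi$. Let $U_i'$ be outputs of $\pi'$ that contain the outputs $U_i$ of $\pi$. In the definition of $I_\eps$, replace $U_i$ by $U'_i$ one index at a time. The $i$-th replacement adds the expected relative entropy of the law of $U_i'$, given $U_i$, the mark and the other current outputs, with respect to $\pr(U_i'\mid U_i)$. By convexity, this can only decrease if the other outputs are taken to be the $U_j$.

Choose the word and the position $i$ with probability proportional to $\mu(w)$. Then $w_i$ has law $p$. Together, the mark, the position and $(U_j)_{j\ne i}$ form an output of $\pi'$ for $\bar w_i$. Hence
$$
I_\eps(\pi')-I_\eps(\pi)\ge\bar d\,\big(J(\pi',\pi')-J(\pi,\pi')\big),
$$
and so
$$
B_\eps(\pi')-B_\eps(\pi)\ge\frac{\bar d}2\big(J(\pi',\pi')-2J(\pi,\pi')+J(\pi,\pi)\big).
$$
The last bracket is the mutual information between outputs of $\pi'$ for $y$ and $\bar y$, conditional on the two outputs of $\pi$ that they contain. It is therefore nonnegative. \qed

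For the rest of this section, $\bf c$ is as in Theorem~\ref{t:main}(ii), and $(\PA,y)$ is the planted pairing with counts $\bf c$. Fix $t\in(0,1)$. An observer is shown each pair independently with probability $t$. The observer is also shown the words at $z$ independent random vertices, where $z$ is uniform on $\{1,\ldots,\lceil\sqrt n\rceil\}$. Posteriors refer to this observation. Let $\xi_v$ be the posterior of the word at $v$. For a shown pair $e$, let $\xi_e$ be the posterior of the letter at either end; the choice does not affect its entropy.

The conditional entropy of the word at a further random vertex is bounded, and is nonincreasing in $z$. Its average decrement is therefore $O(n^{-1/2})$. The chain rule and Pinsker's inequality now give the following {\em decorrelation property}: the joint posterior of the words at any fixed number of random vertices is, in expectation, within $o(1)$ of the product of its marginals.

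\begin{lemma}\label{l:replica}
$\displaystyle H(y\mid\PA)\le\ex\Big(\sum_vH(\xi_v)-\sum_{e\text{ shown}}H(\xi_e)\Big)+o(n)$.
\end{lemma}
\proof Let $H'$ be the conditional entropy of $y$ given the observation. Then $H(y\mid\PA)\le H'+O(\sqrt n)$. Fix $\ell$ and draw $\ell$ independent samples from the posterior. Together they assign a letter of $\mathcal Y^\ell$ to each point, and the letters on a shown pair are conjugate. Let $O$ be the set of points in shown pairs, and put $H_O=\ex\log(|O|-1)!!$.

Given $O$ and $y$, the shown pairs form a uniformly random pairing of $O$ that respects the letters. So their entropy given $O$ is at least $H_O-Cn$, where $C$ does not depend on $\ell$. The joint entropy of the shown pairs and the samples, given $O$, is thus at least $H_O-Cn+\ell H'$. Counting as in \eqref{e:count}, it is at most
$$
H_O+\ex\big(nH(\gamma)-\tfrac12|O|H(\gamma')\big)+O(\log n),
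$$
where $\gamma$ is the empirical law of the words over $\mathcal Y^\ell$, and $\gamma'$ is that of the letters on $O$.

By decorrelation, $\gamma$ is a.a.s.\ within $o(1)$ of $n^{-1}\sum_v\xi_v^{\otimes\ell}$. The entropy of this mixture is at most $\ell n^{-1}\sum_vH(\xi_v)+O(\log\ell)$. Indeed, $\ell$ samples from $\xi_v$ depend on $v$ only through their empirical distribution, which has $\ell^{O(1)}$ possible values. Similarly $\gamma'$ is close to a mixture of $\ell$-th powers, and concavity of entropy gives $\frac12|O|H(\gamma')\ge\ell\sum_eH(\xi_e)-o(n)$ a.a.s. Compare the two bounds and divide by $\ell$. Then let $n\to\infty$ and $\ell\to\infty$ in turn. \qed

Call a point {\em free} if it is not in a shown pair. Let $\hat\sigma$ be the empirical law, over the free points $b$, of the posterior of $\bar y_b$. Let $A_v$ be the set of positions at $v$ that are not free. For a continuous function $\psi(k,A,\xi)$, put
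$$
\Psi(\sigma)=\sum_k\lambda_k\sum_{A\subseteq[k]}t^{|A|}(1-t)^{k-|A|}\int Z\,\psi(k,A,\xi)\prod_{i\in A}\sigma(dm_i),
$$
where the number $Z$ and the distribution $\xi$ are defined by $Z\xi(w)=\mu(w\mid k)\prod_{i\in A}m_i(w_i)/p(w_i)$. This is continuous in $\sigma$. If $\sigma$ is a channel, then $\Psi(\sigma)$ is the mean of $\psi$ when each letter of a random word is observed through $\sigma$ with probability $t$, and $\xi$ is the resulting posterior.

\begin{lemma}\label{l:cavity}
The variable $\Xi=n^{-1}\sum_v\psi(d_v,A_v,\xi_v)-\Psi(\hat\sigma)$ tends to zero in probability.
\end{lemma}
\proof Call $v$ {\em isolated} if $A_v$ is empty. The expected number of loops is $O(1)$, so we may ignore vertices with loops. Given $\PA$, the probability that $A_v=A$ is $(t/(1-t))^{|A|}$ times the probability that $v$ is isolated. So we can compute $\ex\big(\Xi\sum_v\psi(d_v,A_v,\xi_v)\big)$ by summing over isolated $v$ and sets $A$, with this weight, and evaluating the summand after the pairs at the positions in $A$ have also been shown.

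Except with exponentially small probability, the letter frequencies among the free points are $p+o(1)$. Likewise, if $\lambda_k>0$, there are $(1+o(1))(1-t)^k\lambda_kn$ isolated vertices of degree $k$, with word frequencies $\mu(\cdot\mid k)+o(1)$. By symmetry, a.a.s.\ all of these vertices whose words were not shown have posterior $\mu(\cdot\mid k)+o(1)$.

Given $y$ and the observation, the hidden pairs form a uniformly random pairing of the $F$ free points that respects the letters. Let $v$ have word $w$. The probability that its positions $i\in A$ are paired with given distinct free points $b_i$ of other vertices is therefore
$$
F^{-|A|}\Big(\prod_{i\in A}\frac{{\bf 1}\{\bar y_{b_i}=w_i\}}{p(w_i)}+o(1)\Big).
$$
Showing these pairs reweights the posterior by this quantity.

By decorrelation, for all but an $o(1)$ fraction of the choices of $v$ and the $b_i$, the posterior mean of the bracket is $Z+o(1)$, where $m_i$ is the posterior of $\bar y_{b_i}$. Choices with small $Z$ have correspondingly small weight. For almost all the others, decorrelation also shows that the new posterior at $v$ is $\xi+o(1)$, and that the posteriors at all but $o(n)$ vertices change by $o(1)$. Thus $\Xi$ changes by $o(1)$. It follows that
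$$
\ex\Big(\Xi\cdot\frac1n\sum_v\psi(d_v,A_v,\xi_v)\Big)=\ex\big(\Xi\,\Psi(\hat\sigma)\big)+o(1),
$$
which says that $\ex\,\Xi^2\to0$. \qed

\begin{prop}\label{p:planted}
The planted pairing satisfies $H(\PA)\ge H_0-(\beta(\mu)+o(1))n$.
\end{prop}
\proof Pass to a subsequence along which $\hat\sigma$ converges in distribution to a random measure $\sigma$. Its mean is $p$, so it is a channel. Put $\pi=t\sigma+(1-t)\delta_p$. Apply Lemma~\ref{l:cavity} with $\psi=\sum_{i\notin A}\phi(\text{law of }\bar w_i\text{ under }\xi)$, for $\phi$ in a countable dense set of continuous functions. This gives $\sigma=T\pi$ almost surely. Since $\pi\preceq\sigma$, Lemma~\ref{l:mono} gives $B(\pi)\le\beta(\mu)$.

Let $\iota$ be the mutual information between a letter and its output under $\sigma$. For $\pi$ the corresponding quantity is $t\iota$. By Lemma~\ref{l:cavity}, the average of $H(\xi_v)$ converges in distribution to
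$$
H(w\mid k)-\bar d\,t\iota+I_*(\pi).
$$
The letter at a point of a shown pair is seen through two conditionally independent outputs of $\sigma$, one for it and one for its conjugate. So the same lemma shows that the average of $H(\xi_e)$ converges, jointly with the above, to $H(p)-2\iota+J(\sigma,\sigma)$. There are $(t\bar d/2+o(1))n$ shown pairs, and $J(\pi,\pi)=t^2J(\sigma,\sigma)\le tJ(\sigma,\sigma)$. Hence Lemma~\ref{l:replica} gives
$$
\limsup\frac1nH(y\mid\PA)\le H(w\mid k)-\frac{t\bar d}2H(p)+\beta(\mu).
$$
Let $t\to1$, and subtract from $H(\PA,y)=H_0+(f(\mu)+o(1))n$. \qed

\section{A matching first moment bound}\label{s:first}

Let $\mathbb T_\mu$ be the following random labelled tree of buckets. The word at the root has law $\mu$. Each unpaired point, with letter $y$ say, is paired with position $i$ of a new bucket with word $w$, where $(w,i)$ is chosen as in the definition of $T$. This is repeated independently. In this section we show that, if a labelling of a pairing looks locally like $\mathbb T_\mu$, then the pairing has a second labelling whose existence is as unlikely as $e^{-\beta(\mu)n}$.

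The {\em branch} at a point $a$ is the subtree hanging from it. We say that $a$ has {\em level} $0$, and if $c$ has level $j$ then the other points in the bucket of $c'$ have level $j+1$. The {\em shape} of a branch consists of its bucket sizes and the positions at which the buckets are attached. Fix $\eps\in(0,1)$ and give all points independent marks.

\begin{lemma}\label{l:finite}
For every channel $\sigma$ there is a Borel function $Q$ on the simplex, with finitely many values, that has the following property. If $m$ is the posterior of a letter under $\sigma$, then an output of $\sigma$ for that letter can be produced from $Q(m)$ and an independent mark.
\end{lemma}
\proof Divide the relative interior of each face of the simplex into countably many cells, on each of which every nonzero coordinate varies by a factor at most $1+\eps/3$. In each face of positive mass, choose a cell $C$ of positive mass. Merge into $C$ all but finitely many of the other cells of that face. We can do this so that, given any letter, the probability of $C$ grows by a factor at most $1+\eps/3$. Let $Q(m)$ name the resulting cell, and ignore null sets.

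Given $Q(m)$, sample from $\sigma$ conditioned on the original, unmerged cell. Given the letter $y$, the law of this sample is at most
$$
(1+\eps/3)^2\,\frac{m(y)}{p(y)}\,\sigma(dm)\le\frac1{1-\eps}\,\frac{m(y)}{p(y)}\,\sigma(dm).
$$
The required law is $m(y)\sigma(dm)/p(y)$. Use this sample when the mark is blank, which has probability $1-\eps$. When the mark shows $y$, sample from the remaining part of the required law. \qed

Fix a channel $\pi$ with $T\pi=\pi$ and $B(\pi)=\beta(\mu)$. Put $\sigma_j=T_\eps^j\pi$ and $\kappa_j=\kappa(\sigma_j)$. Note that $\sigma_1$ dominates the channel that gives an output of $\pi$ together with an independent mark. By Lemma~\ref{l:mono}, $\sigma_j$ increases to a channel $\sigma$ with $B_\eps(\sigma)\ge\beta(\mu)$. The next lemma realises $\sigma$ as a function of the labelled tree.

\begin{lemma}\label{l:endo}
There is a measurable function $m_a$ of the labelled and marked branch at $a$, the same function for all $a$, with the following property. It has law $\sigma$, and it is the posterior of $y_a$ given the shape and marks of the branch and the values $m_c$ at all levels, including level $0$.
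\end{lemma}
\proof Give the points $c$ of level $j$ independent outputs $U_c$ of $\pi$. Let $g_j$ be the posterior of $y_a$ given these outputs and the shape and marks up to level $j$. Its law is $\sigma_j$. Let $\bar g_j$ be the conditional expectation of $g_j$ given the labelled and marked branch up to level $j$. Under this conditioning the $U_c$ are independent.

Select each point of level $j$ independently with probability $\eps$. Let $g^+$ be the posterior when the letters of the selected points are also given. Its law is dominated by $\sigma_{j+1}$. Let $g_j'$ be computed like $g_j$, but with $U_c$ resampled at the selected points. The data for both $g_j$ and $g_j'$ can be produced from the data for $g^+$. So \eqref{e:pyth} gives $\ex\|g_j-g_j'\|^2\le4(\kappa_{j+1}-\kappa_j)$.

On the other hand, expand $g_j$ into orthogonal components indexed by sets of the independent variables $U_c$. Resampling multiplies the correlation of a component indexed by $s$ variables by $(1-\eps)^s$. Thus $\ex\|g_j-g_j'\|^2\ge2\eps\,\ex\|g_j-\bar g_j\|^2$. Since $\kappa_j$ converges,
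\begin{equation}\label{e:forget}
\ex\|g_j-\bar g_j\|^2\to0.
\end{equation}

For $i>j$, the data for $g_i$ beyond a point of level $j$ form an output of $\sigma_{i-j}\succeq\pi$. From these we can produce the $U_c$. This gives a version of $g_j$ with $\ex\|g_i-g_j\|^2=\kappa_i-\kappa_j$. Together with \eqref{e:forget}, this shows that $\bar g_j$ is a Cauchy sequence in $L^2$. Let $m_a$ be its limit. Then $g_j\to m_a$ in $L^2$ as well, so $m_a$ has law $\sigma$.

For a point $c$ of fixed level, let $g_{j,c}$ be the posterior of $y_c$ computed from the part of the data for $g_j$ that lies in the branch at $c$. Then $g_{j,c}\to m_c$ in probability. Let $\phi$ be a bounded continuous function of the shape, the marks and the $g_{j,c}$, up to a fixed level. Then $\ex\big(({\bf 1}\{y_a=y\}-g_j(y))\phi\big)=0$ for every $y$. Letting $j\to\infty$ proves the last assertion. \qed

\begin{prop}\label{p:first}
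For every star law $\mu$ and $\delta>0$ there are $r$ and $\eta>0$ with the following property. For large $n$, at most $\exp(H_0-(\beta(\mu)-\delta)n)$ pairings have a labelling whose distribution of $r$-neighbourhoods is within $\eta$ of that of $\mathbb T_\mu$. The labelling may use additional letters.
\end{prop}
\proof Choose $\eps$ so small that the entropy of the mark of a word, given its length, is less than $\delta/5$. Take $Q$ from Lemma~\ref{l:finite} for $\sigma$, and put $V_c=Q(m_c)$. Let $X_a$ consist of the shape, the marks and the values $V_c$ in the branch at $a$, up to level $j$. Let $X_a^-$ be the same without $V_a$.

From $V_c$ and the mark of $c$ we can produce an output of $\sigma$, and hence of $\pi$, at each point $c$ of level $j$. Having used these marks, we still obtain outputs of $T\pi=\pi$ at level $j-1$. So, as a channel, $X_a^-$ dominates $\sigma_{j-1}$. By Lemma~\ref{l:endo}, $X_a$ is part of a set of data whose posterior is $m_a$. Hence, by \eqref{e:pyth}, the posteriors given $X_a^-$ and given $X_a$ both tend to $m_a$ in $L^2$ as $j\to\infty$.

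In particular, $V_a$ is measurable with respect to the union of the increasing data $X_a^-$. As $V_a$ has finitely many values, $H(V_a\mid X_a^-)\to0$. Writing $X$ for the channel given by $X_a$, we may therefore fix $j$ so that
\begin{equation}\label{e:choice}
\bar d\,H(V_a\mid X_a^-)<\delta/5,\qquad B_\eps(X)>\beta(\mu)-\delta/5.
\end{equation}

Give each point $a$ the new letter $z_a=(X_a,X_{a'})$, where conjugation exchanges the coordinates. Let $\mu'$ be the resulting star law. Given $y_a$, the two coordinates are independent, so
$$
H(z_a)=2H(X_a)-J(X,X).
$$
For a point $a$ of the root bucket $v$, the variable $X_{a'}^-$ is determined by the mark of $v$, the position of $a$, and $(X_c)_{c\in v}$. Also, by the definition of $I_\eps$, the entropy of $(X_c)_{c\in v}$ given the mark is $\bar dH(X_a)-I_\eps(X)$. Hence the entropy of the new word, given its length, is at most
$$
\delta/5+\bar dH(X_a)-I_\eps(X)+\bar dH(V_a\mid X_a^-).
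$$
With \eqref{e:choice}, these give $f(\mu')<-\beta(\mu)+3\delta/5$.

Now replace $V_c$ by a function of finitely many levels of the branch at $c$ that agrees with it with probability close to $1$. The new alphabet stays within a fixed finite set, so by continuity we still have $f(\mu')<-\beta(\mu)+4\delta/5$. The word at $v$ now depends only on the labelled and marked $r$-neighbourhood of $v$, for some $r$.

Finally, take a labelled pairing as in the statement, and mark its points at random. Apply the same rule along non-backtracking walks, using a dummy symbol where it is undefined. This gives a labelling $z$. Words at distant vertices are independent. So, if $\eta$ is small and $n$ is large, some choice of marks gives counts ${\bf c}'$ with $f({\bf c}'/n)<-\beta(\mu)+9\delta/10$. There are only $n^{O(1)}$ possible ${\bf c}'$, and \eqref{e:count} completes the proof. \qed

\section{The switchings}\label{s:switch}

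A sequence of random labelled pairings {\em converges locally} if, for each $r$, its distribution of $r$-neighbourhoods converges in probability to a fixed distribution. The limit is {\em tree-like} if these distributions are supported on trees.

Proposition~\ref{p:first} needs the local limit to be very close to $\mathbb T_\mu$, with an accuracy that depends on the alphabet. The next result achieves any required accuracy at a price that does not depend on the alphabet. Note that the entropy hypothesis concerns only an auxiliary sequence with the same local limit.

\begin{prop}\label{p:switch}
Let $0<\theta<1/2$. Let $(\PA,y)$ and $(\PA^*,y^*)$ be random labelled pairings over a fixed alphabet, with the same fixed counts $\bf c$, where ${\bf c}/n\to\mu$. Suppose that they have the same tree-like local limit, and that
$$
H(\PA^*,y^*)\ge H_0+(f(\mu)-\theta^2-o(1))n.
$$
Then for any $r$ and $\eta>0$ there is a random pairing $\tilde\PA$, of which $y$ is also a labelling, such that
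\begin{description}
\item{(i)} a.a.s.\ the distribution of $r$-neighbourhoods of $(\tilde\PA,y)$ is within $\eta$ of that of $\mathbb T_\mu$;
\item{(ii)} a.a.s.\ at most $(\theta+o(1))M$ points have different partners in $\PA$ and $\tilde\PA$;
\item{(iii)} $H(\tilde\PA,y)\ge H(\PA,y)-2h(\theta)M-o(n)$.
\end{description}
\end{prop}
\proof Let $L$ be a large constant. Give each pair of $\PA$ an independent uniform {\em class} in $[L]$, and record it on both points. Write $\mathcal C$ for the classes of all the points. We build $\tilde\PA$ in rounds $l=1,\ldots,L$, pairing the points of class $l$ in round $l$.

The {\em view} of a point $a$ of class $l$ is the tree obtained by exploring to depth $2r$ from its bucket, along the pairs of $\tilde\PA$ built in earlier rounds. It records the position of $a$, and the letters and classes of all points met. Let $N(\tau,\tau')$ be the number of points of class $l$ with view $\tau$ whose partner in $\PA$ has view $\tau'$. Let $N(\tau)$ and $N(y)$ count the points of class $l$ with view $\tau$ and with letter $y$. We aim for the table
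\begin{equation}\label{e:table}
N'(\tau,\tau')=\frac{N(\tau)N(\tau')}{N(y)}+O(1)
\end{equation}
when $\tau$ and $\tau'$ have conjugate letters $y$ and $\bar y$ at their starting points, with $N'(\tau,\tau')=0$ otherwise. We can choose $N'$ to be a symmetric table of nonnegative integers, with even diagonal and the same row sums as $N$. To do so, round every entry down to an even integer, and pair up the $O(1)$ remaining points according to their letters.

The switching in round $l$ is as follows. From each entry with $N>N'$, delete a uniformly random set of surplus pairs. Let $F_l$ be the set of points released. Pair $F_l$ uniformly at random subject to having the table $(N'-N)_+$, and keep all the other pairs of class $l$. Let $\theta_l$ be the proportion of the points of class $l$ that lie in $F_l$. Up to $o(1)$, this is the distance between the normalised tables $N$ and $N'$.

We will use one counting fact, which follows from Stirling's formula. Take $m$ points with given views, and pair them uniformly at random, respecting their letters. The probability of obtaining a given possible table is
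\begin{equation}\label{e:tableprob}
\exp\big(-\tfrac12mI+O(\log n)\big),
\end{equation}
where $I$ is the mutual information of the two views, given the letter, under the normalised table.

\step{Step 1: the outcome depends only on the local limit.}
Each round consists of operations of three kinds:
\begin{description}
\item{(a)} tagging each point by a function of a bounded neighbourhood;
\item{(b)} distributing new tags uniformly at random, in prescribed proportions, among the points or pairs with a given tag;
\item{(c)} pairing uniformly at random the points tagged $(\tau,\tau')$ with those tagged $(\tau',\tau)$.
\end{description}
The proportions in (b) are continuous functions of the current local statistics, except for tags of vanishing frequency, which affect $o(n)$ points.

Each operation preserves local convergence to a tree-like limit, for the structure consisting of all old and new pairs and tags. Moreover, the new limit is determined by the old one. This is clear for (a) and (b). For (c), explore the neighbourhoods of two random roots. Each new pair leads to an asymptotically uniform point with the required tag, which is a.a.s.\ far from everything seen so far.

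Hence $\tilde\PA$ has a tree-like local limit, and each $\theta_l$ converges in probability to a constant. These constants are unchanged if we run the procedure on $(\PA^*,y^*)$.

\step{Step 2: proof of (i).}
Regard the class of a point as part of its letter. A {\em pattern} is a finite tree of buckets with specified words, joined at specified positions. Consider a pattern $\Pi$ of diameter at most $2r$ whose pairs have distinct classes. Deleting the pair of highest class splits it into patterns $\Pi_1$ and $\Pi_2$. A copy of either part is determined by the end of the deleted pair, and is visible in the view of that point. So \eqref{e:table} shows that the numbers of homomorphic copies in $\tilde\PA$ satisfy
$$
\#\Pi=\frac{\#\Pi_1\,\#\Pi_2}{N(y)}+O(1),
$$
where $y$ is the letter on the deleted pair and $N$ refers to its class.

The densities of patterns in $\mathbb T_\mu$, with independent classes on its pairs, obey the same recursion. They also agree with the limiting densities in $\tilde\PA$ for single buckets. By induction they agree for all such $\Pi$. In $\mathbb T_\mu$, the pairs within distance $r$ of the root have distinct classes with probability $1-O(1/L)$. So (i) holds if $L$ is large.

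\step{Step 3: proof of (ii).}
By Step 1 we may run the procedure on $(\PA^*,y^*)$. By \eqref{e:count}, its relative entropy with respect to the planted pairing is at most $(\theta^2+o(1))n$. In the planted pairing, given the labels and $\mathcal C$, the classes are paired independently and uniformly subject to the letters.

Let $D_l$ be the expected relative entropy, with respect to this uniform law, of the pairs of class $l$ in $\PA^*$, given the labels, $\mathcal C$ and the pairs of earlier classes. By the chain rule, $\sum_lD_l\le(\theta^2+o(1))n$. Conditioning also on the random choices made in earlier rounds does not change $D_l$, and it determines the views.

There are $n^{O(1)}$ possible tables, and class $l$ has $(1+o(1))M/L$ points. So \eqref{e:tableprob} gives $D_l\ge\frac M{2L}\ex I-o(n)$, where $I$ refers to the table $N$. This $I$ is the relative entropy of the normalised table $N$ with respect to the product table in \eqref{e:table}. Hence $I\ge2\theta_l^2-o(1)$ by Pinsker's inequality. As $M\ge n$, the average of the limits of $\theta_l^2$ is at most $\theta^2$, and (ii) follows.

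\step{Step 4: proof of (iii).}
Condition on $y$ and $\mathcal C$, and write $F=(F_1,\ldots,F_L)$. Let $W_l$ be the number of pairings of $F_l$ that respect the letters, and let $W_l'$ be the number with the prescribed table. Since $\PA$ and $\tilde\PA$ agree outside $F$, part (ii) gives
$$
H(\PA,F\mid\tilde\PA,y,\mathcal C)\le h(\theta)M+\ex\sum_l\log W_l+o(n).
$$
Since the new pairs are chosen uniformly in each round,
$$
H(\PA,F,\tilde\PA\mid y,\mathcal C)\ge H(\PA\mid y,\mathcal C)+\ex\sum_l\log W_l'.
$$
The normalised table $(N'-N)_+$ is at most $1/\theta_l$ times the normalised table $N'$. Under the latter, the views are independent given the letter, up to rounding. So \eqref{e:tableprob} gives
$$
\log(W_l/W_l')\le\tfrac12|F_l|\log(1/\theta_l)+o(n).
$$
By concavity, the sum over $l$ is a.a.s.\ at most $\frac12h(\theta)M+o(n)$, and it is always $O(n)$. Subtracting the first entropy bound from the second, we obtain
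$$
H(\tilde\PA\mid y,\mathcal C)\ge H(\PA\mid y,\mathcal C)-2h(\theta)M-o(n).
$$
Finally, $H(\mathcal C\mid\PA,y)=\frac M2\log L$. Also $H(\mathcal C\mid\tilde\PA,y)\le\frac M2\log L$, because the classes are constant on the pairs of $\tilde\PA$. This proves (iii). \qed

\section{Synthesis}\label{s:synthesis}

To apply Proposition~\ref{p:switch}, we will refine a labelling until looking further reduces $f$ by very little.

Let $x$ be a labelling of a pairing by $\mathcal X$. For a point $a$, let $u_a^0$ be empty. Let $u_a^{K+1}$ consist of the word of the bucket of $a$, the position of $a$, and the values $u^K_{c'}$ for the other points $c$ of that bucket. For $K\ge1$, the {\em depth $K$ refinement} of $x$ is the labelling $y_a=(u_a^K,u_{a'}^K)$, where conjugation exchanges the coordinates. It determines $x$, and it records every $K$-neighbourhood that is a tree.

Suppose that another labelled pairing uses only words that occur in such a refinement. Then its labelling is the depth $K$ refinement of the $\mathcal X$-labelling that it determines. Indeed, by induction on $j\le K$, the first coordinate of each letter, truncated to depth $j$, is the true value of $u_a^j$. Thus \eqref{e:count}, applied to depth $K$ counts, counts the pairs $(\PA,x)$ whose refinement has those counts.

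We also use the fact that, for fixed $r$ and $\gamma>0$, the proportion of pairings with $\gamma n$ vertices on cycles of length at most $r$ is $e^{-\omega(n)}$. Such a pairing has $s=\Theta(n)$ disjoint short cycles, and for small $s/n$ the expected number of such families is at most $C^s/s!$. In particular, a random pairing with entropy $H_0-O(n)$ a.a.s.\ has only $o(n)$ vertices on short cycles.

\medskip
\noindent{\bf Proof of Theorem~\ref{t:main}.\ }
We begin with (ii). In the planted pairing, every letter occurs $\Theta(n)$ times, so the expected number of loops and double pairs is $O(1)$. By Proposition~\ref{p:planted}, there are therefore at least $\exp(H_0-(\beta(\mu)+o(1))n)$ pairings that have a labelling with counts $\bf c$ and at most $\log n$ loops and double pairs. Each loop or repeated pair can be removed by switching it with a distant pair that carries the same letters. This keeps the labelling, and each simple pairing arises in at most $n^{O(\log n)}$ ways. Part (ii) follows.

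\step{The lower bound in (i).}
Let $\mu$ refine $\nu$. Choose a feasible ${\bf c}=u\mu+O(1)$, with $u=(1-o(1))n$, so that $\bf d$ has enough vertices of each degree and the number left over tends to infinity. Apply (ii) to the vertices used by $\bf c$, and put an arbitrary simple graph with the required degrees on the rest, labelled in any way. If the two parts have $M_1$ and $M_2=o(n)$ points, then $(M_1-1)!!\,(M_2-1)!!=e^{H_0-o(n)}$. Hence $\pr(\mathcal E(\nu,\eps))\ge e^{-(\beta(\mu)+o(1))n}$ for every $\eps>0$.

\step{The upper bound in (i).}
It suffices to prove this for a uniformly random pairing. Let $-c$ be the expression involving $\limsup$ in that model. The lower bound shows that $c$ is finite, and we must show that $R(\nu)\le c$. We pass to subsequences without comment.

Let $W_j(\PA)$ be the number of labellings of $\PA$ with profile within $1/j$ of $\nu$. There are $\exp(H_0-(c+o(1))n)$ pairings that have a labelling with profile within $o(1)$ of $\nu$. For each $j$, the integer part of $\log W_j$ takes $O(n)$ values on them. By the pigeonhole principle and a diagonal argument, we may keep a set $\mathcal A$ of $\exp(H_0-(c+o(1))n)$ of these pairings on which
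\begin{equation}\label{e:sj}
\log W_j(\PA)=(s_j+o(1))n
\end{equation}
uniformly, for each fixed $j$. The constants $s_j$ decrease to a limit $s\ge0$.

Let $j_n\to\infty$ so slowly that $\log W_{j_n}=(s+o(1))n$ on $\mathcal A$, and that there are only $e^{o(n)}$ possible count vectors of depth $j_n$. Consider the pairs $(\PA,x)$ with $\PA\in\mathcal A$ and $x$ counted by $W_{j_n}(\PA)$. Choose $(\PA,x)$ uniformly among those that have the most frequent count vector of depth $j_n$. Then
\begin{equation}\label{e:start}
H(\PA,x)\ge H_0+(s-c-o(1))n.
\end{equation}
We may assume that, for every $K$, the depth $K$ counts divided by $n$ converge to a star law $\mu_K$. Each $\mu_K$ refines $\nu$. As $H(\PA)\ge H_0-O(n)$, the sequence $(\PA,x)$ has a tree-like local limit.

The depth $K+1$ counts determine the depth $K$ counts. So \eqref{e:count} and \eqref{e:start} show that $f(\mu_K)$ decreases to a limit $f_\infty\ge s-c$. Let $K_n\le j_n$ tend to infinity slowly. Choose $(\PA^*,x^*)$ uniformly among {\em all} labelled pairings with the same depth $K_n$ counts as $(\PA,x)$. Then
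$$
H(\PA^*,x^*)\ge H_0+(f_\infty-o(1))n,
$$
and $(\PA^*,x^*)$ has the same tree-like local limit as $(\PA,x)$.

Fix $\delta>0$, and choose the remaining parameters in the following order. Choose $j$ with $s_j<s+\delta$. Choose $\theta\in(0,1/2)$ so that
$$
\bar d\,\theta<\frac1{2j},\qquad\bar d\,\big(2h(\theta)+\theta\log|\mathcal X|\big)<\delta.
$$
Choose $K$ with $f(\mu_K)-f_\infty<\theta^2$. Take $r$ and $\eta$ from Proposition~\ref{p:first} for $\mu_K$ and $\delta$.

Apply Proposition~\ref{p:switch} to the depth $K$ refinements $y$ and $y^*$ of $x$ and $x^*$, obtaining $\tilde\PA$. By the observation at the start of this section, $y$ is also the depth $K$ refinement of $x$ in $\tilde\PA$. So part (iii) of that proposition gives
\begin{equation}\label{e:joint}
H(\tilde\PA,x)\ge H(\PA,x)-2h(\theta)M-o(n).
\end{equation}

Next we bound $H(x\mid\tilde\PA)$. A.a.s.\ $\tilde\PA$ differs from $\PA$ on at most $(\theta+o(1))M$ points. Take any labelling of $\tilde\PA$ with profile within $1/j_n$ of $\nu$, and change its letters on those points to get a labelling of $\PA$. The new profile is within $1/j$ of $\nu$. Hence, by \eqref{e:sj},
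$$
H(x\mid\tilde\PA)\le s_jn+\theta M\log|\mathcal X|+o(n).
$$
Combining this with \eqref{e:start} and \eqref{e:joint}, we get
$$
H(\tilde\PA)\ge H_0-(c+2\delta+o(1))n.
$$

On the other hand, by Proposition~\ref{p:switch}(i), $\tilde\PA$ a.a.s.\ lies in the set of pairings counted in Proposition~\ref{p:first}. Therefore
$$
H(\tilde\PA)\le H_0-(\beta(\mu_K)-\delta-o(1))n.
$$
Thus $R(\nu)\le\beta(\mu_K)\le c+3\delta$. Letting $\delta\to0$ completes the proof. \qed

\begin{thebibliography}{99}\small
\bibitem{AB} D. Aldous and A. Bandyopadhyay, A survey of max-type recursive distributional equations, {\em Ann. Appl. Probab.} 15 (2005).
\bibitem{BBS} \'A. Backhausz, C. Bordenave and B. Szegedy, Typicality and entropy of processes on infinite trees, arXiv:2102.02653.
\bibitem{BS} \'A. Backhausz and B. Szegedy, On large-girth regular graphs and random processes on trees, {\em Random Structures Algorithms} 53 (2018).
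\bibitem{BGT} M. Bayati, D. Gamarnik and P. Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs, {\em Ann. Probab.} 41 (2013).
\bibitem{Bl} D. Blackwell, Equivalent comparisons of experiments, {\em Ann. Math. Statist.} 24 (1953).
\bibitem{Bo} B. Bollob\'as, The independence ratio of regular graphs, {\em Proc. Amer. Math. Soc.} 83 (1981).
\bibitem{BC} C. Bordenave and P. Caputo, Large deviations of empirical neighborhood distribution in sparse random graphs, {\em Probab. Theory Related Fields} 163 (2015).
\bibitem{BCG} C. Borgs, J. Chayes and D. Gamarnik, Convergent sequences of sparse graphs: a large deviations approach, arXiv:1302.4615.
\bibitem{Bw} L. Bowen, The ergodic theory of free group actions: entropy and the $f$-invariant, {\em Groups Geom. Dyn.} 4 (2010).
\bibitem{CV} S. Chatterjee and S. R. S. Varadhan, The large deviation principle for the Erd\H os--R\'enyi random graph, {\em European J. Combin.} 32 (2011).
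\bibitem{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a, Information-theoretic thresholds from the cavity method, {\em Adv. Math.} 333 (2018).
\bibitem{DSS} J. Ding, A. Sly and N. Sun, Maximum independent sets on random regular graphs, {\em Acta Math.} 217 (2016).
\bibitem{DM} T. Dominguez and J.-C. Mourrat, Critical point representation of the mutual information in the sparse stochastic block model, preprint (2024).
\bibitem{GSW} P. Gao, Y. Su and N. Wormald, Induced subgraphs in sparse random graphs with given degree sequence, arXiv:1011.3810.
\bibitem{Hu} B. Huang, Convergence of maximum bisection ratio of sparse random graphs, {\em Electron. Commun. Probab.} 23 (2018).
\bibitem{IM} M. Isaev and B. D. McKay, Asymptotic enumeration of graph factors by cumulant expansion, arXiv:2508.18731.
\bibitem{KYMP} S. Kumar, A. J. Young, N. Macris and H. D. Pfister, Threshold saturation for spatially coupled LDPC and LDGM codes on BMS channels, {\em IEEE Trans. Inform. Theory} 60 (2014).
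\bibitem{Ma} K. Marton, Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration, {\em Ann. Probab.} 24 (1996).
\bibitem{McK} B. D. McKay, Independent sets in regular graphs of high girth, {\em Ars Combin.} 23A (1987).
\bibitem{Mo} A. Montanari, Estimating random variables from random sparse observations, {\em Eur. Trans. Telecommun.} 19 (2008).
\bibitem{OAI} OpenAI, The M\'ezard--Parisi formula for diluted spin glasses, preprint (2026), github.com/openai/math.
\bibitem{Ri} O. Rivoire, Properties of atypical graphs from negative complexities, {\em J. Stat. Phys.} 117 (2004).
\bibitem{Su} E. Subag, Free energy landscapes in spherical spin glasses, {\em Duke Math. J.} 173 (2024).
\bibitem{W} N. C. Wormald, Models of random regular graphs, in {\em Surveys in Combinatorics, 1999}, Cambridge University Press, 1999.
\end{thebibliography}

\end{document}
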